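\documentclass[12pt]{article}
\usepackage[UKenglish]{babel}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,microtype}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate]{topsep=0ex,itemsep=0ex,parsep=0ex}
\usepackage[dvipsnames]{xcolor}
\usepackage[margin=28mm]{geometry}
\usepackage[colorlinks,linkcolor={blue!60!black},citecolor=black]{hyperref}
\renewcommand{\baselinestretch}{1.1}
\allowdisplaybreaks
\newcommand{\defn}[1]{\textcolor{Maroon}{\emph{#1}}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\qn}{qn}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\Ent}{H}
\DeclareMathOperator{\Inf}{I}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
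\newtheorem{obs}[thm]{Observation}

\begin{document}
\title{\bf Queue-Number Revisited: Exponential in Treewidth and Not Bounded by Stack-Number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that there are graphs with treewidth $k$ and queue-number $2^{\Omega(k)}$. This matches Wiechert's upper bound of $2^k-1$ up to the constant in the exponent; the previous lower bound was $k+1$. We deduce that graphs with stack-number 3 have unbounded queue-number. Thus queue-number is not bounded by stack-number, which answers a question of Heath, Leighton and Rosenberg from 1992. The number 3 is best possible.
\end{abstract}

\section{Introduction}
\label{Introduction}

Robertson and Seymour showed that excluding a tree as a minor bounds pathwidth~\cite{RS-I}, and that excluding a planar graph bounds treewidth~\cite{RS-V}. Both theorems have product versions. Dujmovi\'c, Hickingbotham, Joret, Micek, Morin and Wood~\cite{Tree} showed that graphs excluding a tree $T$ lie in bounded blow-ups of graphs whose pathwidth depends only on the radius of $T$ (see also~\cite{CJR}). An analogous result, with treewidth in place of pathwidth, holds for an excluded planar graph~\cite{Grid}.

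Product structure theorems serve to transfer bounds from graphs of small width to more complicated graphs. They were introduced to do this for queue-number~\cite{DJMMUW20}, and here the available bound depends greatly on which width is used. Graphs with pathwidth $k$ have queue-number at most $k$~\cite{DMW05}, so graphs excluding a tree $T$ have queue-number at most $|V(T)|-2$ by~\cite{BRST91}. For treewidth, Ganley and Heath~\cite{GH01} asked whether there is any bound at all. Dujmovi\'c, Morin and Wood~\cite{DMW05} proved a doubly exponential bound. Wiechert~\cite{Wiechert17} improved it to $2^k-1$ for treewidth $k$, and gave examples with queue-number at least $k+1$. To our knowledge, no superlinear lower bound has been published. We show that the truth is exponential.

\begin{thm}
\label{Main}
For every $k\in\NN$, there is a bipartite graph with treewidth at most $k$ and queue-number at least $2^{k/768-2}$.
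\end{thm}

Let $f(k)$ be the maximum queue-number of a graph with treewidth at most $k$. Theorem~\ref{Main} and Wiechert's theorem give
\begin{equation}
\label{Summary}
2^{k/768-2}\leq f(k)\leq 2^k-1,
\end{equation}
so $f(k)=2^{\Theta(k)}$. We have not optimised the constant. A graph with treewidth at most $t-2$ has neither $K_t$ nor the $t\times t$ grid as a minor. So, in contrast to an excluded tree, excluding either of these graphs allows queue-number $2^{\Omega(t)}$. Track-number exceeds queue-number~\cite{DMW05}, so Theorem~\ref{Main} also improves the quadratic lower bound in~\cite{DMW05} on the maximum track-number for treewidth $k$ to an exponential one.

The main consequence concerns stack layouts, also known as book embeddings. Heath, Leighton and Rosenberg~\cite{HLR92} asked whether stack-number is bounded by a function of queue-number, and whether queue-number is bounded by a function of stack-number. Dujmovi\'c, Eppstein, Hickingbotham, Morin and Wood~\cite{DEHMW22} answered the first question negatively and left the second open. We answer the second.

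\begin{thm}
\label{Stacks}
For every $q\in\NN$, there is a graph with stack-number at most $3$ and queue-number greater than $q$.
\end{thm}

Three stacks are needed, since graphs with stack-number at most 2 are planar~\cite{BK79}, and planar graphs have bounded queue-number~\cite{DJMMUW20}. The step from Theorem~\ref{Main} to Theorem~\ref{Stacks} uses a reduction of Dujmovi\'c and Wood~\cite{DW05}: if 3-stack graphs had bounded queue-number, then queue-number would be polynomial in stack-number, and hence in treewidth.

We prove Theorem~\ref{Main} with entropy. Each edge of our graph joins a leaf of a rooted tree to one of its ancestors. As in the lower bound constructions of~\cite{Tree,Wiechert17}, every branch is repeated many times, and as in~\cite{DEHMW22}, Ramsey's theorem makes a given layout treat the copies alike. From a $q$-queue layout we then extract a string for each vertex. Given $\log_2(2q)$ bits of advice, the string of a leaf and the string of a neighbour can be translated into each other symbol by symbol. The neighbours of a leaf are the winners of a random knock-out tournament with $\Theta(k)$ rounds, in which each result is announced after a delay. The delay is short enough to keep the treewidth linear in the number of rounds. It is long enough that every round adds a constant to the advice required.

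\section{Background}
\label{Background}

Graphs are finite and simple, and $\NN:=\{1,2,\dots\}$. For integers $a,b$, let $[a,b]:=\{a,\dots,b\}$, $[a,b):=[a,b-1]$ and $[b]:=[1,b]$.

A \defn{tree-decomposition} of a graph $G$ assigns a \defn{bag} of vertices of $G$ to each node of a tree, so that each edge has both ends in some bag, and the nodes whose bags contain any given vertex form a non-empty subtree. The \defn{treewidth} $\tw(G)$ is the least $k$ for which this can be done with bags of size at most $k+1$. Requiring the tree to be a path gives \defn{pathwidth}.

Let $<$ be a linear order of $V(G)$. Edges $vw$ and $v'w'$ \defn{nest} if $v<v'<w'<w$, and \defn{cross} if $v<v'<w<w'$. A \defn{$q$-queue layout} consists of such an order and a partition of $E(G)$ into at most $q$ sets, called \defn{queues}, none of which contains two nested edges. The \defn{queue-number} $\qn(G)$ is the least $q$ for which $G$ has a $q$-queue layout. The \defn{stack-number} $\sn(G)$ is defined in the same way, with crossing in place of nesting.

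Given a $q$-queue layout and an edge $vw$, the \defn{type} of the ordered pair $(v,w)$ records the queue containing $vw$ and whether $v<w$. There are at most $2q$ types, and the next observation is immediate.

\begin{obs}
\label{Monotone}
If $(v,w)$ and $(v',w')$ have the same type, then $v<v'$ implies $w\leq w'$, and $w<w'$ implies $v\leq v'$.
\end{obs}

The following two results are used only for Theorem~\ref{Stacks}.

\begin{lem}[\cite{GH01}]
\label{StackTreewidth}
Every graph $G$ satisfies $\sn(G)\leq\tw(G)+1$.
\end{lem}

\begin{lem}[\cite{DW05}]
\label{Subdivision}
There is a constant $c$ such that for all $s\geq2$, every graph with stack-number at most $s$ has a subdivision with stack-number at most $3$, in which each edge is replaced by a path of length at most $c\ln s$.
\end{lem}

We need a case of the Product Ramsey Theorem. A \defn{box} in $[N]^n$ is a product of $n$ two-element subsets of $[N]$.

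\begin{lem}[see \cite{GRS}]
\label{Ramsey}
For all $n,r\in\NN$ there exists $N\in\NN$ such that, for every $r$-colouring of the boxes in $[N]^n$, there is a product of $n$ four-element subsets of $[N]$ in which all boxes have the same colour.
\end{lem}

All our random variables take finitely many values. We write $\Ent$ for entropy and $\Inf$ for mutual information, with natural logarithms; see~\cite{CT06} for their basic properties. One random variable \defn{determines} another if the second is a function of the first. A \defn{process} is a sequence of random variables, indexed by an interval of integers, in which each term determines all earlier terms.

Fix integers $a<b$ and a process $(\Omega_s:s\in[a,b])$, thought of as public information. For a process $X$ on $[a,b)$, let $\hat X_s:=(X_s,\Omega_s)$ for $s\in[a,b)$, and let $\hat X_b:=(X_{b-1},\Omega_b)$. For processes $X,Y$ on $[a,b)$, define
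\begin{equation}
\label{FirstForm}
\delta(X,Y):=\sum_{s=a}^{b-1}\Inf(Y_s;\hat X_{s+1}\mid\hat X_s).
\end{equation}
Thus $\delta(X,Y)\geq0$ and $\delta(X,X)=0$. The $s$-th term equals $\Ent(Y_s\mid\hat X_s)-\Ent(Y_s\mid\hat X_{s+1})$. Regrouping, and reading $Y_{a-1}$ as a constant, we obtain
\begin{equation}
\label{SecondForm}
\delta(X,Y)=\sum_{s=a}^{b-1}\Ent(Y_s\mid Y_{s-1},\hat X_s)\;-\;\Ent(Y_{b-1}\mid\hat X_b).
\end{equation}
Informally, $\delta(X,Y)$ is the amount of advice needed to produce $Y$ online while reading $X$. It is a form of the directed information of Massey~\cite{Massey90}, and the sum in \eqref{SecondForm} is the causally conditioned entropy of Kramer~\cite{Kramer98}. We prove the properties that we need.

\begin{lem}
\label{Delta}
Let $X,Y,Z$ be processes on $[a,b)$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $X$ and $Z$ are conditionally independent given $(Y,\Omega_b)$, then $\delta(X,Z)\leq\delta(X,Y)+\delta(Y,Z)$.
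\item If $[a,b)$ is partitioned into intervals, then $\delta(X,Y)$ is at least the sum of the values of $\delta$ for the restrictions of $X$ and $Y$ to these intervals.
\item If $\Omega_b$ determines $\Gamma$, then $\delta(X,Y)\geq\sum_c\Pr(\Gamma=c)\,\delta_c(X,Y)$, where $\delta_c$ is $\delta$ computed conditionally on $\Gamma=c$.
\item If $\chi$ takes at most $r$ values and $(X_s,\chi)$ determines $Y_s$ for every $s$, then $\delta(X,Y)\leq\ln r$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By \eqref{FirstForm}, $\delta(X,Z)\leq\delta(X,(Y,Z))$. Expand the right-hand side by \eqref{SecondForm}, and use
\begin{align*}
\Ent(Y_s,Z_s\mid Y_{s-1},Z_{s-1},\hat X_s)&\leq\Ent(Y_s\mid Y_{s-1},\hat X_s)+\Ent(Z_s\mid Z_{s-1},\hat Y_s),\\
\Ent(Y_{b-1},Z_{b-1}\mid\hat X_b)&=\Ent(Y_{b-1}\mid\hat X_b)+\Ent(Z_{b-1}\mid\hat Y_b).
\end{align*}
The equality holds by conditional independence.

(b) Compare the terms of \eqref{FirstForm}. For an interval $[a',b')$ with $b'<b$, only the last term changes. There $(X_{b'},\Omega_{b'})$ is replaced by $(X_{b'-1},\Omega_{b'})$, which does not increase the term. For the final interval no term changes.

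(c) Conditioning on $\Gamma$ does not increase any term of the sum in \eqref{SecondForm}, and does not change the subtracted term.

(d) Let $e_s:=\Ent(\chi\mid Y_s,\hat X_s)$ for $s\in[a,b)$, and let $e_{a-1}:=\Ent(\chi)$. Then
\[
\Ent(Y_s\mid Y_{s-1},\hat X_s)=\Inf(Y_s;\chi\mid Y_{s-1},\hat X_s)\leq e_{s-1}-e_s.
\]
By \eqref{SecondForm}, $\delta(X,Y)\leq\Ent(\chi)\leq\ln r$.
\end{proof}

\section{Proofs}
\label{Proofs}

Theorem~\ref{Main} is trivial for $k<128$. Otherwise it follows from the next result with $h=\lfloor k/128\rfloor$.

\begin{thm}
\label{Precise}
For every $h\in\NN$, there is a bipartite graph $G$ with $\tw(G)\leq128h$ and $\qn(G)\geq2^{h/6-1}$.
\end{thm}

Fix $h$, and let $n:=2\cdot8^h$. We first describe the tournament. For $\ell\in[0,h]$, a \defn{block} of \defn{level} $\ell$ is an interval $[i8^\ell,(i+1)8^\ell)\subseteq[0,n)$, where $i$ is an integer. Let $B^+$ be the block of the same level that immediately follows a block $B$, if there is one. The two blocks of level $h$ are $P:=[0,8^h)$ and $P^+$. A block $B$ of positive level is the union of eight blocks $B_0,\dots,B_7$ of the level below, listed in increasing order and called its \defn{children}.

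Each block $B$ of positive level has two \defn{coins}: a random variable $\alpha_B\in\{0,1\}$ with $\Pr(\alpha_B=0)=\frac18$, and a random variable $\beta_B$ that is uniform on $[7]$. All coins are independent. The coins of $B$ \defn{select} the child $B_i$ with $i=\alpha_B\beta_B$, so each child is selected with probability $\frac18$. The \defn{winner} $w(B)\in B$ is the only element of $B$ if $B$ has level 0, and is the winner of the selected child otherwise.

For $j\in[0,n)$, a block $B$ of positive level is \defn{settled at time $j$} if
\[
\min B+16|B|\leq j.
\]
At time $n$, the settled blocks are defined to be all those with level in $[1,h-1]$. A settled block stays settled, and all blocks of positive level inside it are settled too. The blocks $P$ and $P^+$ are never settled.

Let $T$ be the following rooted tree. For $j\in[0,n]$, it has one node of depth $j$ for each assignment of values to the coins of the blocks settled at time $j$. The parent of a node is given by restricting its assignment. So the root has depth 0 and the leaves have depth $n$. Each leaf specifies the winners of the sixteen blocks of level $h-1$. Let $G_1$ be the graph on $V(T)$ in which each leaf is adjacent to the sixteen ancestors whose depths are these winners, and which has no other edges.

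Now repeat every branch $N$ times. Let $T_N$ have a node $(x;i_0,\dots,i_{j-1})$ for each node $x$ of $T$ with depth $j$, and all $i_0,\dots,i_{j-1}\in[N]$. For $\bi=(i_0,\dots,i_{n-1})\in[N]^n$, denote this node by $x(\bi)$. Note that $x(\bi)$ depends on the coordinate $i_s$ exactly when $x$ has depth greater than $s$. If $y$ is the parent of $x$ in $T$, then $y(\bi)$ is the parent of $x(\bi)$ in $T_N$. Let $G_N$ be the graph on $V(T_N)$ with the edges $x(\bi)y(\bi)$, for $xy\in E(G_1)$ and $\bi\in[N]^n$. It is bipartite, with the leaves forming one side. We show that $G_N$ satisfies Theorem~\ref{Precise} for large $N$.

\begin{lem}
\label{Treewidth}
For every $N\in\NN$, $\tw(G_N)\leq128h$.
\end{lem}

\begin{proof}
Let the bag of a node $y$ of $T_N$ consist of $y$ and those proper ancestors of $y$ that are adjacent in $G_N$ to a leaf in the subtree rooted at $y$. This is a tree-decomposition of $G_N$, and the bag of a leaf has size 17.

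Suppose that $y=x(\bi)$ has depth $j<n$, and that its bag contains its ancestor of depth $i<j$. Let $D$ be the smallest block of positive level that contains $i$ and is not settled at time $j$. Let $B$ be the child of $D$ containing $i$. For some leaf below $x$, the integer $i$ is the winner of a block of level $h-1$. That block contains $B$, so $i=w(B)$ for this leaf. Since $B$ has level 0 or is settled at time $j$, the node $x$ specifies $w(B)$. Hence, given $y$, the block $B$ determines $i$. Since $j-16|D|<\min D\leq j$, there are at most 16 choices for $D$ on each of the $h$ positive levels, and then eight choices for $B$. So the bag has size at most $128h+1$.
\end{proof}

The next lemma contains everything that we use about queue layouts of $G_N$.

\begin{lem}
\label{Labels}
For every $q\in\NN$ there exists $N\in\NN$ with the following property. If $\qn(G_N)\leq q$, then there is a colouring of $E(G_1)$ with $2q$ colours, and for each $s\in[0,n)$ an equivalence relation $\sim_s$ on the nodes of $T$ with depth greater than $s$, such that for all edges $mu$ and $m'u'$ of the same colour, where $m$ and $m'$ are leaves:
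\begin{enumerate}[label=\textup{(\alph*)}]
\item if $u$ and $u'$ have depth greater than $s$, then $m\sim_sm'$ if and only if $u\sim_su'$;
\item if $u$ has depth at most $s$ and $m\sim_sm'$, then $u=u'$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a $q$-queue layout of $G_N$. Each box in $[N]^n$ spans a copy of $G_2$, where each side of the box is identified with $[2]$ in increasing order. Colour the box by the resulting layout of $G_2$. The number of colours depends only on $h$ and $q$. For large $N$, Lemma~\ref{Ramsey} gives a $q$-queue layout of $G_4$ in which all boxes have the same colour.

Any two vectors $\bi,\bj\in[3]^n$ lie in the box whose $s$-th side is $\{i_s,j_s\}$ if $i_s\neq j_s$, and is $\{i_s,4\}$ otherwise. Hence the relative order of $x(\bi)$ and $y(\bj)$ depends only on $x$, $y$ and the signs of the numbers $i_s-j_s$. Similarly, for each edge $mu$ of $G_1$ with $m$ a leaf, the type of $(m(\bi),u(\bi))$ does not depend on $\bi$. Colour $mu$ by this type.

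Fix $s$. For $r\in[3]$, let $x^r:=x(\bi)$, where $i_s=r$ and all other coordinates of $\bi$ equal 1. Consider nodes $x,y$ with depth greater than $s$, possibly equal. Then $x^r\neq y^{r'}$ for $r\neq r'$. Either $x^r<y^{r'}$ for all $r<r'$, which we denote by $x\lhd y$, or $x^r>y^{r'}$ for all $r<r'$, which we denote by $x\rhd y$. Comparing $x^1,y^2,z^3$ shows that both relations are transitive. Define $x\sim_sy$ if $y^2$ lies between $x^1$ and $x^3$; equivalently, if $x\lhd y\lhd x$ or $x\rhd y\rhd x$. This relation is reflexive and symmetric. The first alternative implies $y\lhd y$, and the second implies $y\rhd y$. So if $x\sim_sy$ and $y\sim_sz$, then the same alternative holds for both pairs, and $x\sim_sz$. Thus $\sim_s$ is an equivalence relation.

Let $mu$ and $m'u'$ have the same colour, and suppose that $m\sim_sm'$. By Observation~\ref{Monotone}, $(u')^2$ lies weakly between $u^1$ and $u^3$. If $u$ and $u'$ have depth greater than $s$, this says that $u\sim_su'$. The converse in (a) is proved in the same way. If $u$ has depth at most $s$, then $u^1=u^3$. Hence $(u')^2=u^1$ and $u'=u$, which proves (b).
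\end{proof}

From now on, fix equivalence relations $\sim_s$ as in Lemma~\ref{Labels}. For a node $x$ of $T$ and $s\in[0,n)$, define the \defn{label} $\zeta_s(x)$ as follows. If $x$ has depth greater than $s$, then $\zeta_s(x)$ is the list of the classes of $x$ under $\sim_0,\dots,\sim_s$. Otherwise $\zeta_s(x)$ is the node $x$ itself. In both cases, $\zeta_s(x)$ determines $\zeta_t(x)$ for all $t<s$.

A \defn{trace} is a process on $[0,n)$ whose terms are functions of the coins. A function of the coins \defn{ignores} a coin if it does not depend on that coin. If $c$ is an assignment of values to some of the coins, then $X[c]$ is the trace obtained from a trace $X$ by substituting these values.

The coins define a random root--leaf path $x_0,x_1,\dots,x_n$ in $T$. For each block $B$, define a trace $A^B$ by
\[
A^B_s:=\zeta_s(x_{w(B)}).
\]
A block $B$ is not settled at any time $j\in B$, so $A^{B_i}$ ignores the coins of $B$. Hence
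\begin{equation}
\label{Select}
A^B[c]=A^{B_i}\quad\text{if $c$ is an assignment to the coins of $B$ that selects $B_i$.}
\end{equation}

For $s\in[0,n]$, take the public information to be
\[
\Omega_s:=\big((\alpha_B:\min B\leq s),\ (\beta_B:\max B<s)\big).
\]
So $\alpha_B$ becomes public at the start of $B$, and $\beta_B$ becomes public just after the end of $B$. This schedule is used only in the analysis, and differs from the times at which blocks are settled. For a block $B=[a,b)$, we write $\delta_B$ for $\delta$ on $[a,b)$.

Lemma~\ref{Delta}(a) needs conditional independence. As with the Wasserstein metric, we obtain a true triangle inequality by minimising over couplings. A \defn{coupling} of traces $X$ and $Y$ on $B=[a,b)$ is a random triple $(\Omega',X',Y')$, such that $(\Omega',X')$ is distributed as $(\Omega_b,(X_s:s\in B))$, and $(\Omega',Y')$ is distributed as $(\Omega_b,(Y_s:s\in B))$. Let
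\[
d_B(X,Y):=\min\big(\delta_B(X',Y')+\delta_B(Y',X')\big),
\]
where the minimum is over all couplings, and the public information is read from $\Omega'$. The minimum exists by compactness. Clearly $d_B$ is symmetric and non-negative, and $d_B(X,Y)=0$ if $X_s=Y_s$ for all $s\in B$.

\begin{lem}
\label{Metric}
Let $B=[a,b)$ be a block, and let $X,Y,Z$ be traces.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $d_B(X,Z)\leq d_B(X,Y)+d_B(Y,Z)$.
\item If $B$ has positive level, then $d_B(X,Y)\geq\sum_{i=0}^7d_{B_i}(X,Y)$.
\item If $\Gamma$ is a tuple of coins that appear in $\Omega_b$, then
\[
d_B(X,Y)\geq\sum_c\Pr(\Gamma=c)\,d_B(X[c],Y[c]).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) Take optimal couplings of $X,Y$ and of $Y,Z$. Glue them along their common marginal $(\Omega',Y')$, making $X'$ and $Z'$ conditionally independent given $(\Omega',Y')$. Then $(\Omega',X',Z')$ is a coupling of $X$ and $Z$. Apply Lemma~\ref{Delta}(a) in both directions.

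(b) An optimal coupling on $B$ restricts to a coupling on each child. Apply Lemma~\ref{Delta}(b).

(c) Take an optimal coupling, and condition on its copy of $\Gamma$ being $c$. Then replace these coordinates of $\Omega'$ by fresh coins, independent of everything else. This replacement changes neither value of $\delta_B$. Since the coins are independent, the result is a coupling of $X[c]$ and $Y[c]$. Apply Lemma~\ref{Delta}(c).
\end{proof}

We now attach two costs to a trace $X$ and a block $B$. The first measures how hard it is to stop at the winner while reading $X$. Let $C^B$ be the process on $B$ with $C^B_s:=\min\{w(B),s+1\}$. The \defn{search cost} is
\[
\sigma_B(X):=\delta_B(X,C^B).
\]

\begin{lem}
\label{Search}
Let $B$ be a block, and let $X,Y$ be traces.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $|\sigma_B(X)-\sigma_B(Y)|\leq d_B(X,Y)$.
\item If $B$ has positive level and $X$ ignores the coins of $B$, then
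\[
\sigma_B(X)\geq\ln2+\frac18\sum_{i=0}^7\sigma_{B_i}(X).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $B=[a,b)$, $w:=w(B)$ and $C:=C^B$. Note that $\Omega_b$ determines $C$.

(a) Take an optimal coupling $(\Omega',X',Y')$, and let $C'$ be the copy of $C$ read from $\Omega'$. Since $\Omega'$ determines $C'$, Lemma~\ref{Delta}(a) applies and gives
\[
\sigma_B(X)=\delta_B(X',C')\leq\delta_B(X',Y')+\delta_B(Y',C')\leq d_B(X,Y)+\sigma_B(Y).
\]
The claim follows by symmetry.

(b) We first compare the search cost of an arbitrary trace $X$ with a simpler quantity. For $s\in B$, define the random variables
\[
p_s:=\Pr(w=s\mid\hat X_s),\qquad
\eta_s:=\frac{p_s}{\Pr(w\geq s\mid\hat X_s)},\qquad
Q_s:=\eta_s\prod_{t=a}^{s-1}(1-\eta_t),
\]
where $0/0:=0$. All three are determined by $\hat X_s$. Moreover, $p_s\leq\eta_s\leq1$ and $\sum_sQ_s\leq1$. Let $\lambda_B(X):=\EE[-\ln p_w]$. We claim that for every block $B$,
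\begin{equation}
\label{Sandwich}
\lambda_B(X)\leq\sigma_B(X)\leq\lambda_B(X)+1.
\end{equation}
Given $C_{s-1}$, the variable $C_s$ is constant if $w<s$, and otherwise records whether $w=s$. So by \eqref{SecondForm},
\[
\sigma_B(X)=\EE[-\ln\eta_w]+\sum_{s\in B}\EE[-\one_{w>s}\ln(1-\eta_s)]=\EE[-\ln Q_w].
\]
By Jensen's inequality,
\[
\lambda_B(X)-\sigma_B(X)=\EE\Big[\ln\frac{Q_w}{p_w}\Big]\leq\ln\EE\Big[\frac{Q_w}{p_w}\Big]\leq\ln\EE\Big[\sum_sQ_s\Big]\leq0.
\]
On the other hand, $-(1-z)\ln(1-z)\leq z$ for $0\leq z\leq1$, so
\[
\EE[-\one_{w>s}\ln(1-\eta_s)]=\EE[-\one_{w\geq s}(1-\eta_s)\ln(1-\eta_s)]\leq\EE[\one_{w\geq s}\,\eta_s]=\Pr(w=s).
\]
Summing over $s$ and using $\eta_w\geq p_w$ completes the proof of \eqref{Sandwich}.

Now assume that $X$ ignores the coins of $B$. For $s\in B_i$, let $p'_s:=\Pr(w(B_i)=s\mid\hat X_s)$. Both $w(B_i)$ and $p'_s$ ignore the coins of $B$. The tuple $\Omega_s$ contains $\alpha_B$ but not $\beta_B$. So, on the event that $B_i$ is selected, $p_s=p'_s$ if $i=0$, and $p_s=p'_s/7$ if $i\geq1$. Therefore
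\[
\lambda_B(X)=\frac78\ln7+\frac18\sum_{i=0}^7\lambda_{B_i}(X).
\]
The result follows from \eqref{Sandwich}, since $\frac78\ln7-1>0.7>\ln2$.
\end{proof}

The second cost compares $X$ with the labels of the winner, on blocks that precede the winner. Define the \defn{comparison cost} $\rho_B(X)$ to be 0 if $B$ has level 0. Otherwise, let
\begin{equation}
\label{Rho}
\rho_B(X):=\EE_c\Big[\rho_{B_i}(X[c])+d_{B_{i-1}}(X[c],A^{B_i})\Big].
\end{equation}
Here $c$ is an assignment distributed as $(\alpha_B,\beta_B)$, the child selected by $c$ is $B_i$, and the second term is omitted when $i=0$. Say that $X$ \defn{follows} $B$ if, for every outcome of the coins, $X_s=A^B_s$ for all $s<w(B)$.

\begin{lem}
\label{Comparison}
Let $B$ be a block, and let $X,Y$ be traces.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $|\rho_B(X)-\rho_B(Y)|\leq d_B(X,Y)$.
\item If $X$ follows $B$, then $\rho_B(X)=0$.
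\end{enumerate}
\end{lem}

\begin{proof}
We use induction on the level of $B$. Both claims are trivial at level 0.

(a) With the conventions of \eqref{Rho}, induction and Lemma~\ref{Metric}(a) give
\[
|\rho_B(X)-\rho_B(Y)|\leq\EE_c\big[d_{B_i}(X[c],Y[c])+d_{B_{i-1}}(X[c],Y[c])\big].
\]
By Lemma~\ref{Metric}(b), this is at most $\EE_c[d_B(X[c],Y[c])]$. Both coins of $B$ appear in $\Omega_{\max B+1}$, so Lemma~\ref{Metric}(c) bounds this by $d_B(X,Y)$.

(b) If $c$ selects $B_i$, then $X[c]$ follows $B_i$ by \eqref{Select}. So $\rho_{B_i}(X[c])=0$ by induction. If $i\geq1$, then $X[c]$ and $A^{B_i}$ agree on $B_{i-1}$, so the second term in \eqref{Rho} is also 0.
\end{proof}

For a block $B\subseteq P$, the block $B^+$ exists, and we define the \defn{potential}
\[
\Phi_B(X):=\sigma_B(X)+\rho_B(X)+d_B(X,A^{B^+}).
\]
By Lemmas~\ref{Metric}(a), \ref{Search}(a) and~\ref{Comparison}(a),
\begin{equation}
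\label{Lipschitz}
|\Phi_B(X)-\Phi_B(Y)|\leq3\,d_B(X,Y).
\end{equation}

The next lemma is the main step. To apply induction to the children of $B$, we must replace $X$ by a trace that ignores their coins. Because of the delay in settling, the labels of a node whose depth lies in $B^+$ provide such a trace. The third term of the potential pays for the replacement.

\begin{lem}
\label{Growth}
Let $B\subseteq P$ be a block of level $\ell$. If a trace $X$ ignores the coins of $B$ and of $B^+$, then $\Phi_B(X)\geq\ell\ln2$.
\end{lem}

\begin{proof}
We use induction on $\ell$. The case $\ell=0$ holds since $\Phi_B\geq0$. Now assume that $\ell\geq1$. Let $B_8$ be the first child of $B^+$, so that $B_i^+=B_{i+1}$ for all $i\in[0,7]$. Let
\[
V:=A^{B^+}[\alpha_{B^+}=1].
\]

We claim that $V$ ignores the coins of $B_0,\dots,B_8$. This is vacuous if $\ell=1$. Otherwise, note that $V_s=\zeta_s(x_j)$, where $j$ is the winner of the child of $B^+$ with index $\beta_{B^+}\in[7]$. So $j$ ignores the coins of $B_0,\dots,B_8$. Moreover, for each $i\in[0,8]$,
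\[
j<\min B+2|B|\leq\min B_i+16|B_i|.
\]
Thus none of these blocks is settled at time $j$, and $x_j$ ignores their coins, as claimed. By induction,
\begin{equation}
\label{Induction}
\Phi_{B_i}(V)\geq(\ell-1)\ln2\quad\text{for all }i\in[0,7].
\end{equation}

Since $X$ ignores the coins of $B$, Lemma~\ref{Search}(b) and \eqref{Rho} give
\[
\sigma_B(X)+\rho_B(X)\geq\ln2+\frac18\sum_{i=0}^7\big(\sigma_{B_i}(X)+\rho_{B_i}(X)\big)+\frac18\sum_{i=0}^6d_{B_i}(X,A^{B_{i+1}}).
\]
The coin $\alpha_{B^+}$ appears in $\Omega_{\max B+1}$, and $X$ ignores it. Also $A^{B^+}[\alpha_{B^+}=0]=A^{B_8}$ by \eqref{Select}. So parts (c) and (b) of Lemma~\ref{Metric} give
\begin{align*}
d_B(X,A^{B^+})&\geq\frac18\,d_B(X,A^{B_8})+\frac78\,d_B(X,V)\\
&\geq\frac18\,d_{B_7}(X,A^{B_8})+\frac78\sum_{i=0}^7d_{B_i}(X,V).
\end{align*}
Adding these two bounds, and then using \eqref{Lipschitz} and \eqref{Induction},
\[
\Phi_B(X)\geq\ln2+\frac18\sum_{i=0}^7\big(\Phi_{B_i}(X)+7\,d_{B_i}(X,V)\big)\geq\ln2+\frac18\sum_{i=0}^7\Phi_{B_i}(V)\geq\ell\ln2.\qedhere
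\]
\end{proof}

It remains to show that the labels of a random leaf have small potential.

\begin{proof}[Proof of Theorem~\ref{Precise}]
Let $q$ be the largest integer less than $2^{h/6-1}$. If $q=0$, then a single edge satisfies the theorem. Otherwise, let $N$ be given by Lemma~\ref{Labels}. By Lemma~\ref{Treewidth}, it suffices to show that $\qn(G_N)>q$. Suppose not, and take the colouring and equivalence relations from Lemma~\ref{Labels}.

Define a trace $M$ by $M_s:=\zeta_s(x_n)$. Since $P$ and $P^+$ are never settled, $M$ ignores their coins. By Lemma~\ref{Growth},
\begin{equation}
\label{Lower}
\Phi_P(M)\geq h\ln2.
\end{equation}
Let $u:=x_{w(P)}$ and $u^+:=x_{w(P^+)}$. Each of $w(P)$ and $w(P^+)$ is the winner of a block of level $h-1$, so $x_nu$ and $x_nu^+$ are edges of $G_1$. Let $\chi$ and $\chi^+$ be their colours.

For $s\in P$, the node $u^+$ has depth greater than $s$. Apply Lemma~\ref{Labels}(a) to $\sim_0,\dots,\sim_s$. It shows that, given $\chi^+$, the variables $M_s$ and $A^{P^+}_s$ determine each other. The actual joint distribution of two traces is a coupling, so Lemma~\ref{Delta}(d) gives
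\[
d_P(M,A^{P^+})\leq2\ln(2q).
\]

Define a trace $Y$ by
\[
Y_s:=\begin{cases}\zeta_s(u)&\text{if }s<w(P),\\(u,M_s)&\text{if }s\geq w(P),\end{cases}
\]
where values of the two forms are regarded as distinct. Since $Y$ follows $P$, Lemma~\ref{Comparison}(b) gives $\rho_P(Y)=0$. Since $Y_s$ determines $C^P_s$, \eqref{FirstForm} gives $\sigma_P(Y)=0$.

We claim that, given $\chi$, the variables $M_s$ and $Y_s$ determine each other. Consider two outcomes of the coins with the same value of $\chi$. First suppose that they agree on $M_s$. If $u$ has depth at most $s$ in either outcome, then they agree on $u$ by Lemma~\ref{Labels}(b). Otherwise, they agree on $\zeta_s(u)$ by Lemma~\ref{Labels}(a). In both cases they agree on $Y_s$. Conversely, suppose that they agree on $Y_s$. Then they agree on $M_s$, by Lemma~\ref{Labels}(a) if $Y_s$ has the first form, and trivially otherwise. This proves the claim, and Lemma~\ref{Delta}(d) gives $d_P(M,Y)\leq2\ln(2q)$.

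By Lemmas~\ref{Search}(a) and~\ref{Comparison}(a),
\[
\Phi_P(M)\leq2\,d_P(M,Y)+d_P(M,A^{P^+})\leq6\ln(2q).
\]
With \eqref{Lower}, this implies $q\geq2^{h/6-1}$, contrary to the choice of $q$.
\end{proof}

We finish with Theorem~\ref{Stacks}. The deduction from Theorem~\ref{Main} follows Dujmovi\'c and Wood~\cite{DW05}, and is included for completeness.

\begin{proof}[Proof of Theorem~\ref{Stacks}]
Suppose that every graph with stack-number at most 3 has queue-number at most $q$. Let $k\in\NN$, and let $G$ be the graph given by Theorem~\ref{Main}. By Lemmas~\ref{StackTreewidth} and~\ref{Subdivision}, $G$ has a subdivision $G'$ with $\sn(G')\leq3$, in which each edge is replaced by a path of length at most $r:=\lfloor c\ln(k+1)\rfloor$.

Take a $q$-queue layout of $G'$, and restrict its order to $V(G)$. For each edge $vw$ of $G$ with $v<w$, colour $vw$ by the sequence of types along the corresponding path from $v$ to $w$ in $G'$. At most $r(2q)^r$ colours are used. Suppose that edges $vw$ and $v'w'$ have the same colour, and $v<v'<w'<w$. The two corresponding paths are vertex-disjoint. Applying Observation~\ref{Monotone} at each step along them gives $w<w'$, a contradiction. So each colour class is a queue, and
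\[
2^{k/768-2}\leq\qn(G)\leq r(2q)^r\leq c\ln(k+1)\cdot(k+1)^{c\ln(2q)}.
\]
This is false for large $k$.
\end{proof}

\end{document}
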